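\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[$C^0$ convergence and Weyl curvature]{$C^0$ convergence and regularity theorems for integral bounds on the Weyl curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

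\begin{document}

\begin{abstract}
Let $g_i$ be smooth Riemannian metrics in dimension $n\geq4$ which converge uniformly, with no control on any derivative. We determine what an $L^p$ bound on their Weyl tensors, for any $p>1$, says about the limit. If the limit is smooth, the Weyl tensors converge weakly to the Weyl tensor of the limit. In particular, the Weyl energy is lower semicontinuous in the $C^0$ topology. In dimension four the same holds for each half of the Weyl tensor separately.

If the limit is only continuous and the Weyl tensors tend to zero in $L^p$, then the limit is conformally flat in quasiconformal coordinates. This gives a necessary and sufficient condition for the local solvability of Beltrami systems with continuous coefficients. We also prove that uniform limits of anti-self-dual or Bach-flat metrics are smooth, and of the same type, after a change of coordinates and conformal factor.
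\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Curvature is built from two derivatives of the metric, and yet several curvature conditions survive limits in which no derivative is controlled. For lower bounds on the sectional or Ricci curvature this comes from comparison geometry. For lower bounds on the scalar curvature it is a theorem of Gromov \cite{Gro}. Bamler \cite{Bam} gave a second proof by Ricci flow, and Burkhardt-Guim \cite{BG} developed it into a theory of continuous metrics. Weaker topologies are studied in \cite{LNN,MY}.

This paper treats the corresponding problem in conformal geometry: does the Weyl tensor $W$ pass to $C^0$ limits? There is no sign here to feed into a maximum principle. Moreover $W$ does not see the Ricci curvature, which is what normally controls a metric in harmonic coordinates. The existing regularity theory starts from stronger hypotheses. Liimatainen and Salo \cite{LS2} showed that the Weyl tensor is elliptic in $n$-harmonic coordinates. With Julin \cite{JLS}, they proved that a metric in $C^\alpha\cap W^{1,n}$ with $W=0$ is conformally flat. The compactness theorems of Tian--Viaclovsky \cite{TV1,TV2} and Anderson \cite{And} for Bach-flat metrics assume constant scalar curvature and an $L^2$ bound on the full curvature tensor. None of these hypotheses is available along a sequence which only converges uniformly.

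We show that no such hypothesis is needed. Throughout, $n\geq4$, and $\W$ stands either for the Weyl tensor or, on an oriented four-manifold, for one of its halves $W^\pm$. We regard $\W$ as a $(3,1)$-tensor, so that it is conformally invariant.

\subsection{Main Convergence Theorem}

\begin{theorem}[Weak continuity of the Weyl tensor]\label{thm:main}
Let $g_i$ and $g$ be smooth metrics on $M^n$ with $g_i\to g$ locally uniformly, and let $1<p<\infty$. If $\W_{g_i}$ is bounded in $L^p_{loc}$, then $\W_{g_i}\rightharpoonup\W_g$ weakly in $L^p_{loc}$. With or without this bound, every open set $U\subset M$ satisfies
\begin{equation}\label{eq:lsc}
\int_U|\W_g|^p\,d\vol_g\leq\liminf_{i\to\infty}\int_U|\W_{g_i}|^p\,d\vol_{g_i}.
\end{equation}
\end{theorem}

The case $p=n/2$ says that the conformally invariant Weyl energy is lower semicontinuous in $C^0$. The theorem also covers $1<p<n/2$, where the hypothesis gives no control at small scales.

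\begin{remark}
Some bound is needed for the first assertion. The surfaces $dt^2+e^{2\sin(it)/i}dx^2$ converge uniformly to the plane. Their curvatures $i\sin(it)-\cos^2(it)$ converge to $-1/2$ as distributions. After taking products with $\R^{n-2}$, the Weyl operators on two-forms have a nonzero distributional limit, although the limit metric is flat. Thus the terms quadratic in the first derivatives of the metric can survive in the limit.
\end{remark}

\subsection{Structure of Continuous Limits}

We next allow the limit to be merely continuous. We say that a continuous metric $g$ is \emph{modeled near $x$} on a smooth metric $h$ if some quasiconformal homeomorphism $u$, defined near $x$, satisfies $u^*h=\lambda^2g$ almost everywhere for a measurable function $\lambda>0$.

\begin{theorem}[Regularity of limits]\label{thm:reg}
Let $g_i$ be smooth metrics converging locally uniformly to a continuous metric $g$. Suppose that $\W_{g_i}\to0$ in $L^p_{loc}$ for some $p>1$. Then near each point $g$ is modeled on a smooth metric $h$ with $\W_h=0$. When $\W=W$ we may take $h=g_{euc}$, and when $\W=W^+$ the metric $h$ is anti-self-dual.
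\end{theorem}

Finding flat conformal coordinates for a metric with $\det g=1$ means solving the Beltrami system
\begin{equation}\label{eq:beltrami}
Du^TDu=(\det Du)^{2/n}g.
\end{equation}
In the plane this is always solvable. In higher dimensions it is overdetermined, and the classical integrability condition of Weyl and Schouten requires $g$ to be differentiable. See \cite{IM} for the existence problem with rough coefficients. Theorem~\ref{thm:reg} gives an integrability condition which requires no derivatives of $g$.

\begin{corollary}[Beltrami systems with continuous coefficients]\label{cor:beltrami}
Let $g$ be a continuous metric with $\det g=1$ near $x\in\R^n$, and let $p>1$. Then \eqref{eq:beltrami} has a quasiconformal solution near $x$ if and only if, on some neighborhood of $x$, $g$ is a uniform limit of smooth metrics $g_i$ with $\|W_{g_i}\|_{L^p}\to0$.
\end{corollary}

For critical points of the Weyl energy in dimension four, no curvature bound has to be assumed.

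\begin{theorem}[Bach-flat limits]\label{thm:bach}
Let $g_i$ be smooth Bach-flat metrics on $M^4$ converging locally uniformly to a continuous metric $g$. Then near each point $g$ is modeled on a smooth Bach-flat metric. If $g$ is smooth, then it is Bach-flat.
\end{theorem}

\subsection{Conformal Charts}

These results come from the following a priori estimate. Here and below $B_r(x)$ is the open \emph{cube} of center $x$ and side $2r$, and $B_r=B_r(0)$.

\begin{theorem}[Integral estimates in conformal charts]\label{thm:charts}
Fix $p,m\in(1,\infty)$ and $\eta>0$. There exist $\delta>0$ and $C<\infty$, depending only on $n,p,m,\eta$, with the following property. Let $g$ be a smooth metric on $\overline B_{64}$ with $|g-g_{euc}|\leq\delta$. Then there are a smooth embedding $u:B_8\to\R^n$ and a smooth function $\lambda>0$ such that the matrix $G^{kl}=\langle du_k,du_l\rangle_{\lambda^2g}$ satisfies
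\begin{gather*}
\int_{B_8}|Du-I|^m+|G-I|^m+|G^{-1}-I|^m\leq\eta,\\
\int_{B_8}|G^{-1/2}(\na G)G^{-1/2}|^{2p}\leq C\Big(1+\int_{B_{16}}|\W_g|^p\Big).
\end{gather*}
\end{theorem}

\begin{remark}
Uniform bounds on such charts should not be expected. The map $u(x)=x\log(1/|x|)$ solves \eqref{eq:beltrami} near the origin with a continuous $g$, and it is not Lipschitz.
\end{remark}

Let us describe the proof. We fix the conformal factor with a single $n$-harmonic function, and then take harmonic coordinates. This is a variant of the gauge of \cite{LS2}, with the advantage that it is preserved by affine changes of coordinates. The chart is close to an affine map on every cube, but that affine map may degenerate as the cube shrinks. Renormalizing by a matrix at each scale is the device of Cheeger and Naber's transformation theorem \cite{CN}. Closeness at every scale gives bounds in $L^m$ for large finite $m$. This principle goes back to John \cite{John}, and it is used for the Ricci flow by Lee, Naber and Neumayer \cite{LNN}. These bounds let us treat the equation for $G$ perturbatively on each cube. We then pass from cubes to $L^{2p}$ with the sharp maximal function, as Iwaniec \cite{Iwa} did for the $p$-Laplacian.

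\begin{remark}
The proof uses the maximal theorem, and we do not decide the endpoint $p=1$. Nor do we treat dimension three, or limits whose coefficients are only bounded and measurable.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

This section collects the real-variable facts which replace uniform bounds. All cubes have sides parallel to the axes. We call $r$ the radius of $B=B_r(x)$, and write
\[
\theta B=B_{\theta r}(x),\qquad\|f\|_{m,B}=\Big(\fint_B|f|^m\Big)^{1/m}.
\]
Give $GL_n^+$ the right-invariant Riemannian distance $d$ defined by the Hilbert--Schmidt norm at $I$. The operator norms of $A_1A_2^{-1}$ and its inverse are then at most $e^{d(A_1,A_2)}$. We write $\PP$ for the set of positive definite symmetric matrices.

\subsection{Slowly varying maps}

\begin{definition}
A measurable map $F$ from a cube $\Omega$ to $\R$ or $GL_n^+$ is \emph{$\e$-slow} if every cube $B\subset\Omega$ has a value $F_B$ with
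\[
\fint_B\exp\big(d(F,F_B)/\e\big)\leq2.
\]
It is \emph{normalized} if we may take $F_\Omega=0$, respectively $F_\Omega=I$.
\end{definition}

For fixed $j,m<\infty$ and $\e\leq\e(j,m)$, the definition gives
\begin{equation}\label{eq:moments}
\|e^{jd(F,F_B)}-1\|_{m,B}\leq C(j,m)\,\e.
\end{equation}
It also gives $d(F_B,F_{B/2})\leq C\e$. By Fatou's lemma, a limit in measure of normalized $\e$-slow maps is normalized and $\e$-slow. Each argument below uses \eqref{eq:moments} for finitely many $j$ and $m$, and we always take $\e$ small enough for these.

To recognize slow maps we use the John--Str\"omberg theorem \cite{Str}. Let $f$ be a measurable function on a cube $B$. Suppose that every cube $B'\subset B$ has a constant $c_{B'}$ with $|f-c_{B'}|\leq a$ outside a subset of measure $|B'|/4$. Then
\[
|\{x\in B:|f-c_B|>\tau\}|\leq C_ne^{-\tau/(C_na)}|B|\qquad\text{for all }\tau>0.
\]
Applying this to $f=d(F,F_B)$ gives the following criterion.

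\begin{lemma}\label{lem:JS}
Suppose that every cube $B\subset\Omega$ has a value $F_B$ such that $d(F,F_B)\leq\e$ outside a quarter of $B$. Then $F$ is $C\e$-slow, with the same values $F_B$.
\end{lemma}

\begin{lemma}\label{lem:embed}
Let $u\in W^{1,1}(\Omega;\R^n)$, and suppose that $\Psi=Du^T$ is $\e$-slow with $\e\leq\e(n)$. Then $u$ is continuous and injective. For every cube $B\subset\Omega$ of radius $r$,
\begin{equation}\label{eq:affine}
|\Psi_B^{-T}(u(x)-u(x'))-(x-x')|\leq C\e r\qquad\text{for }x,x'\in\overline B.
\end{equation}
If $u$ is smooth, then $Du$ is invertible at every point.
\end{lemma}

\begin{proof}
By \eqref{eq:moments} we have $\|\Psi\Psi_B^{-1}-I\|_{n+1,B}\leq C\e$, so \eqref{eq:affine} is Morrey's inequality. Taking for $B$ a smallest cube whose closure contains $x$ and $x'$ gives injectivity.

Suppose that $u$ is smooth, and let $B=B_r(x)$ with $r\to0$. Summing over dyadic scales gives $|\Psi_B^{-1}|=O(r^{-C\e})$. Hence $|\Psi(x)\Psi_B^{-1}-I|\leq C\e+O(r^{1-C\e})<1$.
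\end{proof}

\subsection{Approximation by harmonic matrices}

Set $t_n=2n/(n+1)$.

\begin{lemma}\label{lem:harmonic}
Let $\Psi:B_2\to\R^{n\times n}$ be smooth, let $\e\leq\e(n)$, and assume the following.
\begin{enumerate}
\item[(a)] $\|\Psi-I\|_{t_n,B_2}\leq\e$.
\item[(b)] For every cube $B\subset B_2$ and every constant matrix $P$, there is a matrix $H$ of harmonic functions on $B/2$ with $\|\Psi P-H\|_{t_n,B/2}\leq\e\|\Psi P\|_{t_n,B}$.
\end{enumerate}
Then $\Psi$ takes values in $GL_n^+$ on $\overline B_1$, and it is normalized and $C\e$-slow on $B_1$.
\end{lemma}

\begin{proof}
Fix $x\in\overline B_1$ and let $D_k=B_{\theta^k}(x)$. We construct matrices $A_k$, with $A_0=I$, such that
\begin{equation}\label{eq:iteration}
\|\Psi A_k^{-1}-I\|_{t_n,D_k}\leq L\e,\qquad|A_{k+1}A_k^{-1}-I|\leq CL\e.
\end{equation}
For $k=0$ the first bound follows from (a) if $L\geq2^n$. Given $A_k$, apply (b) on $D_k$ with $P=A_k^{-1}$. Then $\|H-I\|_{t_n,D_k/2}\leq CL\e$. Interior estimates give $|H(x)-I|\leq CL\e$, and $|H-H(x)|\leq C\theta L\e$ on $D_{k+1}$. Setting $A_{k+1}=H(x)A_k$, we obtain
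\[
\|\Psi A_{k+1}^{-1}-I\|_{t_n,D_{k+1}}\leq C\theta L\e+C\theta^{-n}\e.
\]
Choose $\theta$ small, then $L$ large, then $\e$ small. This closes the induction.

Now $|A_k^{-1}|\leq Ce^{C\e k}$ and $\Psi$ is Lipschitz near $x$. Therefore
\[
|\Psi(x)A_k^{-1}-I|\leq L\e+O(\theta^ke^{C\e k})<1
\]
for large $k$, so $\Psi(x)\in GL_n^+$. If $B=B_r(x)\subset B_1$ and $\theta^{k+1}<r\leq\theta^k$, put $\Psi_B=A_k$. By \eqref{eq:iteration} and Chebyshev's inequality, Lemma~\ref{lem:JS} applies.
\end{proof}

\section{Construction of the charts}\label{sec:charts}

In this section we choose the conformal factor and the coordinates. Curvature plays no role yet. Dividing $g$ by $(\det g)^{1/n}$, we assume from now on that $\det g=1$.

\begin{proposition}\label{prop:charts}
For every sufficiently small $\e>0$ there is $\delta=\delta(n,\e)>0$ with the following property. Let $g$ be a smooth metric on $\overline B_{64}$ with $|g-g_{euc}|\leq\delta$. Then there is a smooth embedding $u:\overline B_{16}\to\R^n$ with $u(0)=0$ such that:
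\begin{enumerate}
\item up to a constant, $u_1$ is the minimizer of $\int_{B_{64}}|df|_g^n$ with $f=x_1$ on $\pa B_{64}$;
\item $\lambda=|du_1|_g$ is positive, and $u_1,\dots,u_n$ are harmonic for $h=\lambda^2g$;
\item $\log\lambda$ and $\Psi=Du^T$ are normalized and $\e$-slow on $B_{16}$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to obtain (3) with $C\e$ in place of $\e$.

\medskip
\emph{Step 1: The conformal factor.} Let $f$ be the minimizer in (1). For a cube $B\subset B_{64}$, let $H$ minimize the Euclidean $n$-energy on $B$ with the boundary values of $f$. Comparing the two energies gives $\int_B|\na f|^n\leq(1+C\delta)\int_B|\na H|^n$. The function $(f+H)/2$ is a competitor for $H$, so Clarkson's inequality yields
\begin{equation}\label{eq:clarkson}
\|\na f-\na H\|_{n,B}\leq C\delta^{1/n}\|\na f\|_{n,B}.
\end{equation}
In particular $\|\na f-e_1\|_{n,B_{64}}\leq C\delta^{1/n}$.

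Suppose that $\|\na f-a\|_{n,B}\leq\e|a|$ for some $a\neq0$, and that $\delta^{1/n}\leq\e$. Normalize so that $|a|=1$ and $B=B_1$. Then $\|\na H-a\|_{n,B}\leq C\e$. By the interior $C^{1,\alpha}$ estimate \cite{DiB,Tol}, we have $|\na H-a|\leq1/2$ on $B/2$ when $\e$ is small. There $H-a\cdot x$ solves the linear equation
\[
\big(\delta_{kl}+(n-2)\nu_k\nu_l\big)\pa_k\pa_l(H-a\cdot x)=0,\qquad\nu=\na H/|\na H|,
\]
whose coefficients are uniformly H\"older. Schauder estimates give $\|\na H-a\|_{C^1(B/4)}\leq C\e$. The vector $a'=\na H(0)$ therefore satisfies $|a'-a|\leq C\e$, and
\[
\|\na f-a'\|_{n,\theta B}\leq C\theta\e+C\theta^{-1}\delta^{1/n}\leq\e|a'|
\]
if we choose first $\theta=\theta(n)$ and then $\delta$ small.

Iterate this at a point $x\in\overline B_{32}$, starting from $B_{32}(x)$ and $a_0=e_1$. The resulting vectors satisfy $|a_k|\geq(1-C\e)^k$. Since $g$ is smooth, $f$ is locally $C^{1,\alpha}$ with $\alpha=\alpha(n)$; to see that $\alpha$ is independent of $g$, apply \cite{DiB,Tol} after rescaling about $x$. If $\na f(x)=0$, then $|a_k|=O(\theta^{k\alpha})$, which is impossible for small $\e$. So $\na f\neq0$ on $\overline B_{32}$, and $f$ is smooth there. By Chebyshev's inequality and Lemma~\ref{lem:JS}, $\log\lambda$ is normalized and $C\e$-slow on $B_{32}$.

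\medskip
\emph{Step 2: The coordinates.} Put $w=\lambda^{n-2}$ and $A=wg^{-1}$. A function $v$ is $h$-harmonic exactly when $\dv(A\na v)=0$. The function $u_1=f$ solves this equation. For $k\geq2$, let $u_k$ be the solution on $B_{32}$ with boundary values $x_k$. We check the hypotheses of Lemma~\ref{lem:harmonic}, rescaled to $B_{32}$.

Testing the equation with $u_k-x_k$ gives
\[
\int_{B_{32}}w|\na u_k-e_k|^2\leq C\int_{B_{32}}w^{-1}|I-A|^2\leq C\e^2.
\]
Since $t_n<2$, H\"older's inequality and \eqref{eq:moments} give (a).

Each column of $\Psi P$ is the gradient of a solution $v$. Fix a cube $B$ of radius $r$, and multiply $w$ by a constant so that $(\log w)_B=0$. The Caccioppoli and Sobolev inequalities give
\[
\fint_{B/2}w|\na v|^2\leq Cr^{-2}\|w\|_{n,B}\Big\|v-\fint_Bv\Big\|^2_{2n/(n-1),B}\leq C\|\na v\|^2_{t_n,B}.
\]
Let $V=1_{B/2}(I-A)\na v$. Since $1/t_n=1/2+1/(2n)$, we have
\[
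\|V\|_{t_n,B/2}\leq\|w^{-1/2}(I-A)\|_{2n,B/2}\,\|w^{1/2}\na v\|_{2,B/2}\leq C\e\|\na v\|_{t_n,B}.
\]
On $B/2$ we have $\Delta v=\dv V$, so $\na v-\na\Delta^{-1}\dv V$ is harmonic there. The Calder\'on--Zygmund inequality gives (b). Lemmas~\ref{lem:harmonic} and \ref{lem:embed} now finish the proof, after subtracting $u(0)$.
\end{proof}

\section{Integral estimates for the metric coefficients}\label{sec:estimates}

We now bring in the curvature and prove Theorem~\ref{thm:charts}. We first write down an elliptic system for the metric, then estimate it on a single cube, and finally combine the cubes.

\subsection{The elliptic system}

Let $h$ be a smooth metric in coordinates $y$, with inverse matrix $G$. Let $\xi$ be a constant unit vector. We say that $G$ is \emph{in gauge} if $G(\xi,\xi)$ is constant and the coordinates are harmonic, that is,
\begin{equation}\label{eq:gauge}
\pa_kG^{kl}-\tfrac12G^{kl}\tr(G^{-1}\pa_kG)=0.
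\end{equation}
The metric of Proposition~\ref{prop:charts} is in gauge in the coordinates $y=u(x)$, with $\xi=e_1$. It stays in gauge, for a new $\xi$, after an affine change of $y$ and a constant rescaling of $h$.

Let $\W'$ be the linearization of $G\mapsto\W_h$ at $G=I$. Define a homogeneous second order operator with constant coefficients by
\[
\A_\xi\gamma=\Big(\W'\gamma,\ \pa_j\big(\pa_k\gamma^{kl}-\tfrac12\pa_l\tr\gamma\big),\ \pa_j\pa_k\gamma(\xi,\xi)\Big).
\]
The tensor $\W_h$ is the sum of a term linear in $\pa^2G$ and a term quadratic in $\pa G$. Together with \eqref{eq:gauge}, this shows that a metric in gauge satisfies
\begin{equation}\label{eq:system}
\A_\xi G=\pa_j\big(a^j(G)\pa G\big)+b(G)(\pa G,\pa G)+(\W_h,0,0).
\end{equation}
Here $a^j$ and $b$ are universal smooth functions on $\PP$ with $a^j(I)=0$. They and their derivatives grow at most polynomially in $|G|+|G^{-1}|$.

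\begin{lemma}\label{lem:symbol}
The symbol of $\A_\xi$ is injective at every nonzero covector.
\end{lemma}

\begin{proof}
Let $|\zeta|=1$ and let $\gamma$ lie in the kernel of the symbol at $\zeta$. Write
\[
\gamma=\gamma_0+\zeta\otimes a+a\otimes\zeta+cI,\qquad\gamma_0\zeta=0,\quad\tr\gamma_0=0.
\]
By diffeomorphism and conformal invariance, the symbol of $\W'$ only sees $\gamma_0$. Up to a nonzero constant, it sends $\gamma_0$ to the $\W$ part of the Kulkarni--Nomizu product $R$ of $\zeta\otimes\zeta$ and $\gamma_0$. For $X\perp\zeta$ we have $R(\zeta,X,\zeta,X)=\gamma_0(X,X)$, and the Ricci tensor of $R$ is $\gamma_0$. The Weyl part of $R$ therefore satisfies
\[
W(\zeta,X,\zeta,X)=\frac{n-3}{n-2}\,\gamma_0(X,X).
\]
Reflection in $\zeta^\perp$ preserves $R$. When $n=4$ it exchanges $W^+$ and $W^-$, so if one half vanishes then both do. In every case $\gamma_0=0$.

The second component of the symbol now gives $a=\frac{n-2}2c\,\zeta$. The third gives $c\,(1+(n-2)(\zeta\cdot\xi)^2)=0$. Hence $\gamma=0$.
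\end{proof}

Thus $\A_\xi^*\A_\xi$ is elliptic. The multiplier $\B=(\A_\xi^*\A_\xi)^{-1}\A_\xi^*$ is a left inverse of $\A_\xi$, homogeneous of degree $-2$. The operator $\pa^2\B$ is bounded on $L^t$ for $1<t<\infty$, and the kernel of $\pa\B$ is $O(|y|^{1-n})$. These bounds are uniform in $\xi$.

\subsection{Estimates on a single cube}

Let $u$ and $\lambda$ be as in Proposition~\ref{prop:charts}, with $\delta$ so small that $e^{-\e}\leq g\leq e^\e$. As a function of $x$, we have $G=\lambda^{-2}\Psi^Tg^{-1}\Psi$. We use $\na$ for derivatives in $x$ and $\pa$ for derivatives in $y$. Set
\[
E=|G^{-1/2}(\na G)G^{-1/2}|,\qquad K=|\W_g|^{1/2},\qquad N(B)=\|E\|_{s,B}+\|K\|_{s,B},
\]
where $s>2$ is fixed. The function $E$ is unchanged when $G$ is replaced by $P^TGP$ for a constant invertible matrix $P$. This allows us to renormalize on each cube.

\begin{lemma}\label{lem:cube}
Let $\e\leq\e(n,s)$ and $\sqrt\e\leq\theta\leq1/4$. For every cube $B\subset B_{16}$ of radius $r$,
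\begin{align}
\fint_{B/2}E&\leq C_0\big(\e r^{-1}+\sqrt\e\,N(B)\big),\label{eq:mean}\\
\inf_{c\in\R}\fint_{\theta B}|E-c|&\leq C_0\big(\theta+\theta^{-n}\sqrt\e\big)N(B),\label{eq:osc}
\end{align}
where $C_0=C_0(n,s)$.
\end{lemma}

\begin{proof}
Write $N=N(B)$ and $\mathcal E=\e N+rN^2$. We first prove
\begin{equation}\label{eq:rough}
\fint_{B/2}E\leq C(\e r^{-1}+\mathcal E),\qquad\inf_c\fint_{\theta B}|E-c|\leq C\theta N+C\theta^{-n}\mathcal E.
\end{equation}
By translating and rescaling we may take $B=B_1$.

\medskip
\emph{Step 1: Renormalization.} Compose $u$ with an affine map and multiply $h$ by a constant, so that $u(0)=0$, $\Psi_B=I$ and $(\log\lambda)_B=0$. This changes neither $E$ nor $K$, and $G$ stays in gauge. By \eqref{eq:affine}, $|u(x)-x|\leq C\e$ on $B$. Hence $u(B)$ contains $U=B_{3/4}$, while $u(B_{1/2})\subset B_{2/3}$ and $u(B_\theta)\subset B_{2\theta}$.

Let $\rho=\exp(d(\Psi,I)+|\log\lambda|+\e)$. For some $j=j(n)$, the quantities $|G^{\pm1}|$ and $(\det Du)^{\pm1}$ are at most $C\rho^j$, and
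\begin{gather*}
|G-I|+|a(G)|\leq C(\rho^j-1),\qquad\big|E-|\pa G|\big|\leq(\rho^j-1)E,\\
|b(G)|\,|\pa G|^2+|\W_h|\leq C\rho^j(E^2+K^2).
\end{gather*}
Here $\W_h$ is measured by its components in the coordinates $y$. Write \eqref{eq:system} as $\A_\xi G=\pa_jV^j+Z$, and fix $t\in(1,\frac n{n-1})$. Since $s>2$, H\"older's inequality and \eqref{eq:moments} give the following bounds in the variable $y$:
\begin{equation}\label{eq:sources}
\begin{aligned}
\|V\|_{L^t(U)}&\leq C\e N,&\qquad\|Z\|_{L^1(U)}&\leq CN^2,\\
\|G-I\|_{L^1(U)}&\leq C\e,&\qquad\|\pa G\|_{L^1(U)}&\leq CN.
\end{aligned}
\end{equation}

\medskip
\emph{Step 2: Comparison with the linear system.} Put $G'=\B\big(\pa_j(1_UV^j)+1_UZ\big)$ and $H=G-G'$. Then $\|\pa G'\|_{L^t(U)}\leq C\mathcal E$, and $\A_\xi^*\A_\xi H=0$ on $U$. By \eqref{eq:sources} and the Poincar\'e inequality for $G'$, the function $H$ lies within $C(\e+\mathcal E)$ of a constant in $L^1(U)$. Also $\|\pa H\|_{L^1(U)}\leq C(N+\mathcal E)$. Interior estimates give
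\[
\sup_{B_{2/3}}|\pa H|\leq C(\e+\mathcal E),\qquad\sup_{B_{2\theta}}|\pa H-\pa H(0)|\leq C\theta(N+\mathcal E).
\]
We return to the variable $x$ by one more application of H\"older's inequality, which is possible because $t>1$. This gives
\[
\int_{B_{1/2}}\big|E-|\pa H|\circ u\big|\,dx\leq C\e N+C\|\pa G'\|_{L^t(U)}\leq C\mathcal E.
\]
Both inequalities in \eqref{eq:rough} follow, the second with $c=|\pa H(0)|$.

\medskip
\emph{Step 3: Removing the quadratic term.} We return to a cube of arbitrary radius $r$. If $rN\leq\sqrt\e$, then $\mathcal E\leq2\sqrt\e N$, and the lemma follows from \eqref{eq:rough}.

Otherwise let $r'=r/\lceil rN/\sqrt\e\rceil$, which is comparable to $\sqrt\e/N$. Divide $B/2$ into congruent cubes $D_j/2$, where $D_j$ has radius $r'$. The $D_j$ lie in $B$ and have bounded overlap. Since $s>2$, the average of $N(D_j)^2$ over $j$ is at most $CN^2$. Averaging the first inequality of \eqref{eq:rough} over the $D_j$, we get
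\[
\fint_{B/2}E\leq C\big(\e/r'+\e N+r'N^2\big)\leq C\sqrt\e\,N.
\]
This implies \eqref{eq:mean}, and also \eqref{eq:osc} with $c=0$.
\end{proof}

\subsection{From cubes to $L^q$}

The next lemma concerns arbitrary functions. We will apply it to smooth metrics and also to their limits.

\begin{lemma}\label{lem:real}
Fix $2<s<q_0\leq q<\infty$ and $C_0$, and let $\e\leq\e(n,s,q_0,q,C_0)$. Let $E\in L^{q_0}(B_{2R})$ and $K\in L^q(B_{2R})$ be nonnegative. Suppose that \eqref{eq:mean} and \eqref{eq:osc} hold for all cubes $B\subset B_{2R}$ and all $\theta\in[\sqrt\e,1/4]$. Then
\[
\|E\|_{q,B_R}\leq C\big(R^{-1}+\|K\|_{q,B_{2R}}\big),\qquad C=C(n,s,q_0,q,C_0).
\]
\end{lemma}

\begin{proof}
Rescale so that $2R=1$. Let $\zeta(x)=(1-|x|_\infty)_+$ and $f=\zeta E$, and extend $f$ and $K$ by zero. Let $M_sf(x)$ be the supremum of $\|f\|_{s,B}$ over cubes containing $x$. We estimate the oscillation of $f$ on a cube $D=B_\ell(z)\subset B_1$ in terms of maximal functions at any point of $D$.

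\medskip
\emph{Case 1: $\ell\leq\theta^{n+1}\zeta(z)$.} On $B=\theta^{-1}D$ the function $\zeta$ is comparable to $\zeta(z)$. On $D$ it differs from $\zeta(z)$ by at most $\theta^{n+1}\zeta(z)$. Also $\fint_DE\leq\theta^{-n}\|E\|_{s,B}$. So \eqref{eq:osc} gives
\[
\inf_c\fint_D|f-c|\leq C\big(\theta+\theta^{-n}\sqrt\e\big)(M_sf+M_sK).
\]

\emph{Case 2: $\ell>\theta^{n+1}\zeta(z)$.} By the Vitali lemma, cover $D$ by cubes $D_j/2$, where $D_j=B_{\zeta(z_j)/2}(z_j)$, $z_j\in D$, and the cubes $D_j/10$ are disjoint. Since $\zeta$ is Lipschitz, the $D_j$ have bounded overlap. They all lie in $C_\theta D$. On each of them, \eqref{eq:mean} gives
\[
\int_{D_j/2}f\leq C|D_j|\big(1+\sqrt\e\,\|f\|_{s,D_j}+\|K\|_{s,D_j}\big).
\]
Summing with H\"older's inequality, we get $\fint_Df\leq C_\theta(1+\sqrt\e\,M_sf+M_sK)$. This case includes $D=B_1$.

\medskip
Let $f^\#$ be the dyadic sharp maximal function of $f$ on $B_1$. Given $\eta\in(0,1)$, choose first $\theta$ and then $\e$ small. The two cases show that on $B_1$
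\begin{equation}\label{eq:sharp}
f^\#+\fint_{B_1}f\leq\eta M_sf+C_\eta(1+M_sK).
\end{equation}

We do not yet know that $f\in L^q$, so we truncate. Let $\varphi(\tau)=\tau^{q_0}\min(\tau,T)^{q-q_0}$. Then $\int\varphi(f)<\infty$, $\varphi(2\tau)\leq2^q\varphi(\tau)$, and $\varphi(\tau)/\tau^{q_0}$ is nondecreasing. Integrating the good-$\lambda$ inequality of Fefferman and Stein \cite{FS} against $\varphi'$ gives
\[
\int_{B_1}\varphi(f)\leq C\int_{B_1}\varphi\Big(f^\#+\fint_{B_1}f\Big).
\]
Since $q_0>s$, integrating the weak-type inequality for $M_s$ against $\varphi'$ gives $\int\varphi(M_sf)\leq C\int\varphi(f)$. Both constants are independent of $T$. By \eqref{eq:sharp},
\[
\int\varphi(f)\leq C\eta^{q_0}\int\varphi(f)+C_\eta\Big(1+\int K^q\Big).
\]
Fix $\eta$ so that the first term on the right can be absorbed, and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charts}]
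Take the chart of Proposition~\ref{prop:charts}. The first estimate follows from \eqref{eq:moments}. The function $E$ is continuous on $\overline B_{16}$. So the second estimate follows from Lemmas~\ref{lem:cube} and \ref{lem:real} with $2<s<q_0=q=2p$.
\end{proof}

\subsection{Second derivatives}

The matrix $G$ need not be uniformly elliptic. We can still control its second derivatives where it lies in a compact subset of $\PP$.

\begin{lemma}\label{lem:second}
Let $G$ be smooth and in gauge on $\Omega\subset\R^n$. Let $\Omega'\Subset\Omega$, $1<t<\infty$ and $\phi\in C_c^\infty(\PP)$. Then
\[
\|\phi(G)\pa G\|_{W^{1,t}(\Omega')}\leq C\big(1+\|\pa G\|_{L^{2t}(\Omega)}^2+\|\W_h\|_{L^t(\Omega)}\big),
\]
where $C$ depends only on $n,t,\phi,\Omega,\Omega'$.
\end{lemma}

\begin{proof}
By a partition of unity on $\PP$ and linear changes of coordinates, we may assume that $\phi$ is supported where $|a(G)|\leq\eta$, for a small $\eta=\eta(n,t)$. Take a cutoff $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega'$, and put $P_k=\chi\phi(G)\pa_kG$. Then
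\[
\pa_jP_k=\chi\phi(G)\pa_j\pa_kG+O(1+|\pa G|^2).
\]
Write $\A_\xi=A^{jk}\pa_j\pa_k$. By \eqref{eq:system},
\[
|\pa_jP_k-\pa_kP_j|+|A^{jk}\pa_jP_k|\leq C_n\eta|\pa P|+C(1+|\pa G|^2+|\W_h|).
\]
The first order operator on the left has injective symbol. Indeed, at a covector $\zeta\neq0$ its first part forces $P_k=\zeta_k\gamma$, and then $\gamma=0$ by Lemma~\ref{lem:symbol}. The Calder\'on--Zygmund inequality therefore bounds $\|\pa P\|_{L^t}$ by the $L^t$ norm of the right side. The term containing $\eta$ can be absorbed.
\end{proof}

\section{Convergence and regularity of limits}\label{sec:limits}

We first construct a limit chart, and then deduce the remaining results of the introduction.

\subsection{The limit chart}\label{sub:limit}

Let $g_i\to g$ locally uniformly, with $g$ continuous and $\W_{g_i}$ bounded in $L^p_{loc}$. Fix exponents
\[
1<t<p,\qquad2<s<2p,\qquad q=\max(2p,2n),
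\]
and take $\e$ small in terms of them. Work in coordinates centered at a given point, and normalize the determinants to be $1$. After a linear change and a rescaling, Proposition~\ref{prop:charts} applies to $g_i$ for all large $i$.

Let $u_i,\lambda_i,\Psi_i,E_i,K_i$ be the resulting objects. Let $h_i=(u_i)_*(\lambda_i^2g_i)$, and let $G_i$ be its inverse matrix as a function of $y$. By \eqref{eq:moments}, $\lambda_i^{\pm1}$ and $\Psi_i^{\pm1}$ are bounded in $L^m(B_{16})$, with $m$ as large as we need. By Theorem~\ref{thm:charts}, $E_i$ is bounded in $L^{2p}(B_8)$. Also $|u_i(x)-x|\leq C\e$, so $u_i(B_8)\supset B_6$ and $u_i(B_4)\subset B_5$. H\"older's inequality now shows that
\begin{equation}\label{eq:ybounds}
\|G_i^{\pm1}\|_{W^{1,2t}(B_6)}+\|\W_{h_i}\|_{L^t(B_6)}\leq C.
\end{equation}

\begin{proposition}\label{prop:limit}
After passing to a subsequence, the following hold.
\begin{enumerate}
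\item On $B_{16}$, $u_i\to u$ uniformly, while $\lambda_i\to\lambda$ and $Du_i\to Du$ in measure. The map $u$ is injective, $Du^T$ is $\e$-slow, and $\dv(\lambda^{n-2}g^{-1}\na u)=0$.
\item On $B_6$, $G_i\to G$ and $\pa G_i\to\pa G$ in measure. The metric $h=G^{-1}$ satisfies $u^*h=\lambda^2g$ almost everywhere on $B_4$.
\item $\W_{h_i}$ converges weakly in $L^t(B_6)$ to a tensor $\overline\W$. The matrix $G$ solves \eqref{eq:system} in distributions, with $\overline\W$ in place of $\W_h$.
\item $E_i\to E$ in $L^s(B_4)$, where $E=\big|(G^{-1/2}\pa G\,G^{-1/2})(u)\cdot Du\big|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The argument for \eqref{eq:clarkson}, applied to $g_i$ and $g_j$, shows that the first components of the $u_i$ form a Cauchy sequence in $W^{1,n}$. So $\lambda_i\to\lambda$ in measure, and $A_i=\lambda_i^{n-2}g_i^{-1}$ converges in $L^4$. Pass to a subsequence so that $u_i\to u$ uniformly and weakly in $W^{1,m}$. Test $\dv(A_i\na u_i)=0$ with $\chi(u_i-u)$, where $\chi\geq0$ is a cutoff. This gives
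\[
\int\chi\,A_i\na(u_i-u)\cdot\na(u_i-u)\to0.
\]
Hence $Du_i\to Du$ in measure. The rest of (1) follows by passing to the limit and applying Lemma~\ref{lem:embed}.

The Jacobians of $u_i$ and $u$, and their reciprocals, are bounded in $L^2$. So these maps and their inverses send sets of measure $\tau$ to sets of measure at most $C\sqrt\tau$. The inverses also converge uniformly on $B_6$. By Lusin's theorem, convergence in measure is therefore preserved by composition with $u_i$ or $u_i^{-1}$.

By \eqref{eq:ybounds} we may assume that $G_i^{\pm1}\to G^{\pm1}$ almost everywhere and weakly in $W^{1,2t}$. For each $\phi\in C_c^\infty(\PP)$, Lemma~\ref{lem:second} and Rellich's theorem show that $\phi(G_i)\pa G_i\to\phi(G)\pa G$ in $L^1_{loc}$. Outside a set of uniformly small measure, $G_i$ lies in a fixed compact subset of $\PP$. Hence $\pa G_i\to\pa G$ in measure. Composing with $u_i$ gives the identity in (2). It also gives $E_i\to E$ in measure, and (4) follows because $s<2p$.

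Finally, $a^j(G_i)\pa G_i$ and $b(G_i)(\pa G_i,\pa G_i)$ converge in measure. They are bounded in a Lebesgue space of exponent greater than $1$, so they converge in $L^1$. This proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that $g$ is smooth. The first component of $u$ is the $n$-energy minimizer for $g$, up to a constant. So $\lambda$ is smooth and positive by Proposition~\ref{prop:charts}. By Proposition~\ref{prop:limit}(1) and elliptic regularity, $u$ is smooth. By Lemma~\ref{lem:embed} it is a diffeomorphism onto its image. Hence $h$ is a smooth metric on $u(B_4)$.

The first component of \eqref{eq:system} is an identity for every smooth metric. Comparing it with Proposition~\ref{prop:limit}(3) gives $\overline\W=\W_h$ on $u(B_4)$.

By conformal invariance, $\W_{g_i}=u_i^*\W_{h_i}$. Let $\Theta$ be a smooth test tensor density supported in $B_4$. Its push-forwards $(u_i)_*\Theta$ converge in measure to $u_*\Theta$ and are bounded in $L^{2t/(t-1)}$. So they converge in $L^{t/(t-1)}$, and
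\[
\int\langle\W_{g_i},\Theta\rangle=\int\langle\W_{h_i},(u_i)_*\Theta\rangle\longrightarrow\int\langle\W_h,u_*\Theta\rangle=\int\langle\W_g,\Theta\rangle.
\]
This applies near every point and to every subsequence, which proves weak convergence.

To prove \eqref{eq:lsc}, we may assume that the right side is finite and pass to a subsequence realizing it. Apply the first assertion on $U$. On compact subsets of $U$ the norms and volume forms of $g_i$ converge uniformly, so \eqref{eq:lsc} follows from weak lower semicontinuity of the $L^p$ norm. \qed

\subsection{Proof of Theorem~\ref{thm:reg} and Corollary~\ref{cor:beltrami}}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
\emph{Step 1: Continuity of the limit metric.} We have $K_i\to0$ and $E_i\to E$ in $L^s(B_4)$. So $E$ satisfies \eqref{eq:mean} and \eqref{eq:osc} on $B_4$ with $K=0$. Since $E\in L^{2p}(B_4)$, Lemma~\ref{lem:real} gives $E\in L^{2n}(B_2)$. By H\"older's inequality, $G^{\pm1}\in W^{1,n+1}(B_1)$. Thus $G$ is continuous and positive definite on $B_1$. The identity $u^*h=\lambda^2g$ then shows that $u$ is quasiconformal near the origin.

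\medskip
\emph{Step 2: Smoothness.} Since $\W_{h_i}\to0$ in measure, we have $\overline\W=0$. Fix $y_0\in B_1$, and change $y$ linearly so that $G(y_0)=I$. The system \eqref{eq:system} still holds, because it holds for each $G_i$ in the new coordinates.

Suppose that $\pa G\in L^\sigma_{loc}$ with $\sigma>n$. Let $P=\chi(G-I)$, where $\chi$ is a cutoff supported near $y_0$. Then
\[
\A_\xi P=\pa_j(\tilde a^j\pa P+V^j)+Z,\qquad V\in L^\infty,\quad Z\in L^{\sigma/2}.
\]
Here $V$ and $Z$ have compact support, and $\tilde a$ is the restriction of $a(G)$ to the support of $\chi$. Applying $\pa\B$, we get
\[
\pa P-\pa\B\pa_j(\tilde a^j\pa P)\in L^\sigma\cap L^{\sigma'}
\]
for any $\sigma'\in(\sigma,\infty)$ with $1/\sigma'>2/\sigma-1/n$. If the support of $\chi$ is small, then so is $\|\tilde a\|_\infty$, and a Neumann series gives $\pa P\in L^{\sigma'}$. Iterating, we find $\pa G\in L^\sigma_{loc}$ for every finite $\sigma$.

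Difference quotients in the same equation now give $G\in W^{2,\sigma}_{loc}$ for every finite $\sigma$. Repeated differentiation shows that $G$ is smooth. The first component of \eqref{eq:system} then says that $\W_h=0$. When $\W=W$, the Weyl--Schouten theorem provides flat conformal coordinates for $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:beltrami}]
The condition is sufficient by Theorem~\ref{thm:reg}. Conversely, let $u$ be a quasiconformal solution of \eqref{eq:beltrami}, and let $u_\sigma$ be its mollification at scale $\sigma$. Suppose that $x_j\to x_\infty$ in the domain of $u$, and that $\sigma_j\to0$. By compactness of quasiconformal maps \cite{Vai}, a subsequence of
\[
v_j(z)=\frac{u(x_j+\sigma_jz)-u(x_j)}{|u(x_j+\sigma_je_1)-u(x_j)|}
\]
converges locally uniformly to a quasiconformal map of $\R^n$. Measured with the constant metric $g(x_\infty)$ on the source, the dilatations of the $v_j$ tend to $1$ on compact sets. By lower semicontinuity of the dilatation and Liouville's theorem \cite{Vai,IM}, the limit is a linear map $P$ with $P^TP$ a positive multiple of $g(x_\infty)$.

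Positive multiples of $Du_{\sigma_j}(x_j)$ therefore converge to $P$. It follows that, on any compact set, $Du_\sigma$ is invertible for small $\sigma$ and
\[
(\det Du_\sigma)^{-2/n}Du_\sigma^TDu_\sigma\longrightarrow g
\]
uniformly. These metrics are smooth and have $W=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bach}}

Let $n=4$ and $\W=W$. Recall that Bach-flatness is conformally invariant. We use two known results.

The first is the local $\e$-regularity theorem of Tian and Viaclovsky \cite{TV1}. Consider a Bach-flat metric of constant scalar curvature on a relatively compact geodesic ball of radius $r$, with Sobolev constant at most $C_S$. If $\|\Rm\|_{L^2}$ is small in terms of $C_S$, then $|\na^k\Rm|\leq C(k,C_S)r^{-2-k}$ on the ball of half the radius, for every $k$.

The second is that a quasiconformal map between smooth Riemannian manifolds which is conformal almost everywhere is a smooth conformal diffeomorphism; see \cite{LS1}.

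\medskip
\emph{Step 1: The case where $W_{g_i}$ is bounded in $L^6_{loc}$.} Use Section~\ref{sub:limit} with $p=6$ and $t=5/2$. By \eqref{eq:ybounds}, the matrices $G_i^{\pm1}$ are bounded in $W^{1,5}$, so $G_i$ takes values in a fixed compact subset of $\PP$. Lemma~\ref{lem:second} then bounds $h_i$ in $W^{2,5/2}(B_5)$.

Since $5/2>2$, on a small round ball $D$ of fixed radius we can solve
\[
-6\Delta_{h_i}\psi_i+R_{h_i}\psi_i=0,\qquad\psi_i|_{\pa D}=1,
\]
with $1/2\leq\psi_i\leq2$ and $\psi_i$ bounded in $W^{2,5/2}$. The metrics $\psi_i^2h_i$ are scalar-flat, Bach-flat and uniformly equivalent to $g_{euc}$. Their curvature is bounded in $L^{5/2}$, and is therefore small in $L^2$ on a smaller fixed ball. By \cite{TV1}, all covariant derivatives of their curvature are bounded near the origin.

Pass to harmonic coordinates for $\psi_i^2h_i$. Along a subsequence, these coordinates converge in $C^1$ as functions of $y$, and the metrics written in them converge smoothly. Composing with $u_i$, we obtain charts $v_i\to v$ and Bach-flat metrics $h_i'\to h'$ in $C^\infty$ such that
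\begin{equation}\label{eq:bachcharts}
v_i^*h_i'=\mu_i^2g_i,\qquad v^*h'=\mu^2g,\qquad\mu_i\leq2\lambda_i.
\end{equation}
The map $v$ is quasiconformal, so $g$ is modeled on $h'$. If $g$ is smooth, then $v$ is smooth and $g$ is Bach-flat.

We record one more consequence. If $g$ is flat, then $W_{h'}=0$. Since $|W_{g_i}|=\mu_i^2|W_{h_i'}|\circ v_i$ and $\lambda_i$ is bounded in $L^{12}$, it follows that
\begin{equation}\label{eq:strong}
W_{g_i}\to0\quad\text{strongly in }L^6_{loc}.
\end{equation}

\medskip
\emph{Step 2: The $L^6_{loc}$ bound always holds.} Suppose not. Then in some chart, along a subsequence, $g_i\to g$ uniformly on $\overline B_1$ and $\int_{B_{1/2}}|W_{g_i}|^6\to\infty$. Let $\zeta(x)=1-|x|_\infty$ and define
\[
r_i(x)=\sup\Big\{r\leq\zeta(x):\ r^8\int_{B_r(x)}|W_{g_i}|^6\leq1\Big\}.
\]
The function $r_i$ is positive and Lipschitz on $B_1$, and it equals $\zeta$ near $\pa B_1$. So $\zeta/r_i$ attains its maximum at a point $x_i$, and these maxima tend to infinity.

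Rescale about $x_i$ so that $B_{r_i(x_i)}(x_i)$ becomes $B_1$, and call the resulting metrics $\tilde g_i$. They are Bach-flat and satisfy $\int_{B_1}|W_{\tilde g_i}|^6=1$. By the choice of $x_i$, we have $r_i\geq r_i(x_i)/2$ wherever $\zeta\geq\zeta(x_i)/2$. Hence $W_{\tilde g_i}$ is bounded in $L^6_{loc}(\R^4)$. Since $g$ is continuous, a subsequence of $\tilde g_i$ converges locally uniformly to a constant metric. This contradicts \eqref{eq:strong} and completes the proof. \qed

\end{document}
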